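# The Gap Conjecture for Minimal Volume Fails in Dimension Six

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov's gap conjecture predicts that a closed $n$-manifold whose minimal volume is less than a constant $\epsilon(n)$ has minimal volume zero. It holds for $n\le 4$. We show that it fails for $n=6$: for every $k\ge1$ there is a closed $6$-manifold whose minimal volume is comparable to $1/k$. The lower bound comes from lifting the nilpotent structure of a collapsed metric to a covering space, and from an integrality property of the holonomy along its singular set.

## 0. Introduction

A basic question about collapsing with bounded curvature is whether a manifold that can be made small can be made arbitrarily small. Following Gromov [Gr], let $\operatorname{MinVol}(M)$ be the infimum of the volumes of the metrics with $|\sec|\le1$ on a closed manifold $M$. The classical result on its vanishing is the following.

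**Theorem 0.1** ([CG1,2]). *A closed $n$-manifold with $|\sec|\le 1$ and sufficiently small volume has an F-structure of positive rank. A closed manifold with a polarized F-structure of positive rank has minimal volume zero.*

The two statements differ by the word "polarized", which excludes singular orbits. An example of Januszkiewicz [CG1, Example 1.9] shows that the difference is real, but its volume is not small. Gromov's *gap conjecture* asserts that $\operatorname{MinVol}(M^n)<\epsilon(n)$ implies $\operatorname{MinVol}(M^n)=0$ (see [Ro2]). It follows from Gauss–Bonnet for $n=2$ and from Theorem 0.1 for $n=3$. The closest earlier results are these.

**Theorem 0.2** ([Ro1], [CR]). *Let $M$ be a closed $n$-manifold with $|\sec|\le1$. Then $M$ has a polarized F-structure of positive rank if $n=4$ and $\operatorname{vol}(M)<\epsilon(4)$, or if $\operatorname{diam}(M)\le d$ and $\operatorname{vol}(M)<\epsilon(n,d)$.*

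In the published literature the conjecture is open for $n\ge5$ (cf. [Lö, §1.4]). The simplicial volume has no gap for $n\ge 4$ [HL], but this does not decide the question, because it vanishes once the minimal volume is small [Gr]. Our main result is a counterexample.

**Theorem A** (No gap in dimension six). *There is a constant $C$ such that for every integer $k\ge1$ there is a closed connected oriented $6$-manifold $M_k$ with*
$$\frac1{Ck}\le \operatorname{MinVol}(M_k)\le \frac Ck .$$

By Theorem 0.1, no $M_k$ has a polarized F-structure of positive rank. So the first part of Theorem 0.2 does not extend to dimension six, and the diameter bound in the second part cannot be removed. We make no claim about other dimensions.

The lower bound is a case of a new obstruction. Let $H=\Bbb H^3/\Gamma$ be an oriented hyperbolic manifold of finite volume with cusp tori $T_j$. Let $E\to H$ be a principal circle bundle whose Euler class $c$ satisfies $c(T_j)\ne0$ for all $j$.

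**Theorem B.** *Let $\alpha\in H^2(H;\Bbb Z)$ satisfy $\alpha(T_j)=\lambda_jc(T_j)$ with $\lambda_j\in\Bbb Z$, and put $\lambda_*=1+\max|\lambda_j|$. If a closed oriented $6$-manifold $M$ has a map $f:M\to E$ with*
$$\langle p_1(M)\cup f^*\alpha,[M]\rangle\neq0,$$
*then $\operatorname{MinVol}(M)\ge 1/(C\lambda_*)$, where $C$ is a universal constant.*

Parts of our argument resemble the method of Rong and Yao [RY]. They lift the nilpotent structure of a collapsed manifold to the universal cover, separate its compact part from the contractible quotient, and take centers of mass. They also identify torus bundles only up to automorphisms of the torus. We lift to the cover determined by $\Gamma$, and use centers of mass to represent $\alpha$ by a form that is basic for the compact part. In the examples, an automorphism of the torus serves as a gluing map. No theorem of [RY] is needed.

The proof of Theorem B runs as follows. By Bott's residue method [Bo], the number in Theorem B localizes to a nonzero integer $D$ on the codimension two singular set. The normal bundle of this set has a holonomy angle $t$ around the collapsed circles. As in the Duistermaat–Heckman theorem [DH], $D$ is spread uniformly over the values of $t$. If the volume is small, then for most levels of $t$ only surfaces of small area over the cusps contribute. Stokes' theorem on these surfaces makes $s\mapsto sD$ almost constant modulo $1$ on most of $[0,1]$, which is impossible.

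Section 1 collects the tools. Section 2 proves Theorem B. Section 3 constructs the $M_k$ and proves Theorem A. Throughout, $C$ denotes a universal constant that may change from line to line.

## 1. Preliminaries

### a. Nilpotent Killing structures

We use Theorems 1.3 and 1.7 of [CFG], in the form in which they are proved in §§5–8 there. Fix a small universal $\epsilon>0$.

**Theorem 1.1** ([CFG]). *Let $(M^6,g_0)$ be closed with $|\sec|\le1$. There is a metric $g$ with $\frac12g_0\le g\le 2g_0$ and $|\operatorname{Rm}|\le C$, and there are finitely many connected open sets $V_i$ (charts). Each $V_i$ carries a locally constant sheaf $\mathfrak n_i$ of nilpotent Lie algebras of Killing fields, and the following hold.*

(1.1.1) *On the frame bundle $F(V_i)$, the sheaf $\mathfrak n_i$ acts locally freely. Its orbits are the fibers of an $O(6)$-equivariant Riemannian submersion $F(V_i)\to Y_i$. Each fiber is a compact nilmanifold $\Lambda_i\backslash N_i$ with a left invariant metric, $\operatorname{diam}<\epsilon$ and $\operatorname{diam}^2|\sec|<\epsilon$.*

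(1.1.2) *On $V_i\cap V_j$, one of $\mathfrak n_i,\mathfrak n_j$ is an ideal in the other.*

(1.1.3) *$V_i=\{\delta_i<10\}$, where $\delta_i$ is smooth, constant on the orbits of every $\mathfrak n_j$, and $|d\delta_i|\le C$. Put $V_i^a=\{\delta_i<a\}$. The sets $V_i^1$ cover $M$. Each chart has diameter at most $C$ and meets at most $C$ others.*

(1.1.4) *Over $V_i^9$, the fibers have second fundamental form at most $C$, and $Y_i$ has $|\sec|\le C$ and convexity radius at least $1/C$.*

The $\delta_i$ are obtained, after shrinking the charts of [CFG], by mollifying distance functions to saturated sets. Mollification in normal coordinates commutes with local isometries. In the same way, compact invariant sets have invariant cutoff functions.

A field is an *isotropy field* at $p$ if it vanishes at $p$. Let $\upsilon_i$ be the supremum of the volumes of the fibers over $V_i^8$.

**Lemma 1.2.**

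(1.2.1) *$\sum\upsilon_i\le C\operatorname{vol}(M)$. If $\operatorname{vol}(M)<1/C$, no orbit of $\mathfrak n_i$ in $V_i^8$ is a point.*

(1.2.2) *The isotropy algebra at $p$ is central. It is spanned by logarithms of elements of $\Lambda_i$ that are trivial in $\pi_1(M)$.*

(1.2.3) *Suppose $\mathfrak n_i$ has no isotropy in $V_i^8$, and let $p\in V_i^7$. Then $|\nabla X|\le C|X|$ at $p$ for all $X\in\mathfrak n_i$. If a flow of $\mathfrak n_i$ returns to $p$ and its differential is the rotation of a single $2$-plane, the order of this rotation divides a universal integer $Q$.*

(1.2.4) *If $\dim\mathfrak n_i\le4$, no nonzero isotropy field lies in $[\mathfrak n_i,\mathfrak n_i]$.*

*Proof.* By (1.1.4), fiber volumes are comparable over balls of a fixed radius in $Y_i$, and these balls have volume at least $1/C$. So $\upsilon_i\le C\operatorname{vol}(V_i)$. A fiber over a point orbit is an orbit of a subtorus of $O(6)$, so it has volume at least $1/C$. This proves (1.2.1).

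If $R(p)=0$, then $\operatorname{ad}R$ is both skew and nilpotent, hence zero. The isotropy algebra is the Lie algebra of the stabilizer of a point of $Y_i$. The identity component of this stabilizer sweeps out a torus in the fiber, which projects to $p$. This proves (1.2.2).

For (1.2.3), suppose a circle subgroup of $O(6)$ has a sufficiently small orbit in $Y_i$ over $V_i^7$. The center of mass of that orbit is a fixed point, and it yields an isotropy field. So there is no such circle. A plane rotation of order at least $q$ that fixes a point of $Y_i$ gives a circle orbit of diameter at most $C/q$. This bounds the order.

Now let $\xi=\nabla X(p)$ have norm one. The action field of $\xi$ on $Y_i$ has length at most $|X(p)|$ at the corresponding point. Given $r\in(0,1)$, Dirichlet's theorem provides $1\le T\le T(r)$ and $\xi'\ne0$ with $\exp\xi'=1$ and $|T\xi-\xi'|\le r$. The circle generated by $\xi'$ has an orbit of length at most $T(r)|X(p)|+Cr$. Hence $|X(p)|\ge1/C$.

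For (1.2.4), a nonabelian $\mathfrak n_i$ is the Heisenberg algebra, its sum with $\Bbb R$, or the filiform algebra of dimension four. In each case a nonzero central element of $[\mathfrak n_i,\mathfrak n_i]$ spans the last nonzero term of the lower central series. The lattice is generated by elements of length at most $2\operatorname{diam}$, and the norm of the bracket is at most $C\sqrt{\max|\sec|}$. So an iterated commutator gives a closed orbit of this last term with length less than $1$, if $\epsilon$ is small. A closed orbit of an isotropy field through a frame at $p$ is a closed geodesic of $O(6)$, which is longer. ∎

### b. Circle bundles

Connection forms on circle bundles have integral $1$ on the fibers. The curvature of $\omega$ is $d\omega$, and we fix signs so that it represents the Euler class. The standard formulas for a metric $g_B+\phi^2\omega^2$, with $\phi$ a function on $B$, give
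$$|\operatorname{Rm}|\le C\big(|\operatorname{Rm}_B|+\phi^{-1}|\nabla^2\phi|+|\nabla\phi||d\omega|+\phi|\nabla d\omega|+\phi^2|d\omega|^2\big).\tag{1.3}$$
For constant $\phi$, the Levi-Civita connection differs from the product connection by $O(\phi|d\omega|)$.

**Lemma 1.4.** *Let $W$ be a compact manifold of dimension at most five. Let $b$ be a $2$-form on $W$ that is pulled back from $\partial W$ on a collar. A metric on $\partial W$ with $|\operatorname{Rm}|+|b|+|\nabla b|\le C$ extends to a metric on $W$ that is a product near $\partial W$ and satisfies such a bound, with a larger universal constant.*

*Proof.* Take any extension that is a product on the collar, and multiply its lengths by a large $A$. Then attach a collar $dr^2+\phi(r)^2g_{\partial W}$. Here $\phi$ passes from $A$ to $1$, is constant near the ends, and satisfies $|\phi'|,|\phi''|\le\phi$. ∎

### c. The fundamental group of $E$

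The group $\pi=\pi_1(E)$ is a central extension of $\Gamma$ by the fiber class $\gamma$. We use two elementary facts.

(1.5.1) A virtually nilpotent subgroup of $\Gamma$ is abelian. If it is nontrivial, it lies in a unique maximal abelian subgroup $P$. This $P$ is its own normalizer, and it is cyclic or a cusp group. On $\Bbb H^3/P$ we have $\alpha=\lambda c$, where $\lambda$ is $0$ or some $\lambda_j$.

(1.5.2) The preimage in $\pi$ of a cusp group is a Heisenberg lattice, since $c(T_j)\neq 0$. Hence a nilpotent subgroup of $\pi$ that meets $\langle\gamma\rangle$ trivially is cyclic. If $x\notin\langle\gamma\rangle$, the commensurator of $\langle x\rangle$ projects to a cyclic subgroup of $\Gamma$.

## 2. Proof of Theorem B

Take a metric with $|\sec|\le1$ on $M$, and replace it by the metric of Theorem 1.1. Put $\mathcal V=\operatorname{vol}(M)$. We may assume that $\mathcal V$ is smaller than any given universal constant.

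### d. The compact part of the lifted structure

The kernels of $\Lambda_i\to\pi$ and $\Lambda_i\to\Gamma$ determine rational ideals $\mathfrak k_i\subset\mathfrak v_i\subset\mathfrak n_i$. The orbits of $\mathfrak v_i$ remain compact in the $\Gamma$-cover of $M$. Isotropy fields lie in $\mathfrak k_i$ by (1.2.2). We call a chart

- *vertical* if $\mathfrak v_i=\mathfrak n_i$;
- *cyclic* if $\mathfrak k_i=\mathfrak v_i\ne\mathfrak n_i$, so that the image of $\Lambda_i$ in $\pi$ is infinite cyclic and noncentral;
- *mixed* otherwise.

Among the charts with $p\in V_i^3$, one with smallest $\mathfrak n_i$ is called *active* at $p$. We denote its algebras by $\mathfrak n(p)$ and $\mathfrak v(p)$. Note that $\mathfrak n(p')\subset\mathfrak n(p)$ for $p'$ near $p$.

The common zero set of a nonzero isotropy algebra is invariant and has even codimension. By (1.2.1) it has dimension $4$ or $2$. Let $S_i$ and $\Sigma_i$ be the sets of points of $V_i^8$ at which these two cases occur. Put $\Sigma=\bigcup(\Sigma_i\cap\overline{V_i^6})$. By (1.1.2), this compact set lies in the embedded invariant surface $\bigcup(\Sigma_i\cap V_i^7)$.

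**Lemma 2.1.** *There are a $1$-form $\theta$ on $M$ and a closed $2$-form $a$ representing $f^*\alpha$, with the following properties.*

(2.1.1) *Near each $p$, the fields of $\mathfrak v(p)$ annihilate $a$ and $d\theta$. If a closed orbit of such a field represents $\gamma^m$, then $\theta$ has integral $m$ on it.*

(2.1.2) *On the union of the nonvertical $V_i^4$, we have $a=\lambda\, d\theta$, where $\lambda$ is a locally constant integer and $|\lambda|\le\lambda_*$.*

(2.1.3) *On each cyclic $V_i^4$, we have $d\theta=0$, and $\theta$ has integral zero on loops in the orbits of $\mathfrak n_i$.*

(2.1.4) *$a=0$ near $\Sigma$.*

*Proof.* Lift the projection of $f$ to an equivariant map $\hat f$ from the $\Gamma$-cover of $M$ to $\Bbb H^3$. For $p$ over $V_i$, take the compact $\mathfrak v_i$-orbit of a frame at $p$, and push its normalized Riemannian measure to $\Bbb H^3$. Let $\hat f_i(p)$ be the center of mass [GK]. The map $\hat f_i$ is smooth, equivariant, and constant on $\mathfrak v_i$-orbits.

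Choose an invariant partition of unity $\phi_i$ supported in the $V_i^2$. Replace $\hat f(p)$ by the center of mass of the points $\hat f_i(p)$ with weights $\phi_i(p)$. The new map is constant along $\mathfrak v(p)$ on a ball of fixed radius about $p$. It is equivariantly homotopic to the old one, and we change $f$ accordingly. Let $\theta$ be the pullback of a connection form on $E$, and $a$ the pullback of a form representing $\alpha$. Then (2.1.1) holds.

Let $W$ be a component of the union of the nonvertical charts. By (1.1.2) and (1.5.1), $\pi_1(W)$ maps into a maximal abelian subgroup $P\subset\Gamma$. So $a-\lambda\,d\theta=d\beta$ on $W$, with $\beta$ pulled back from $\Bbb H^3/P$. Subtract $d(\kappa\beta)$ from $a$, where $\kappa$ is an invariant cutoff equal to $1$ on the nonvertical $V_i^7$. This gives (2.1.2) on those sets and preserves (2.1.1).

Now let $W$ be a component of the union of the cyclic charts. The images of the $\Lambda_i$ are commensurable with one group $\langle x\rangle$, and $\pi_1(W)$ commensurates it. By (1.5.2), $W$ maps to $\Bbb H^3/Z$ for a cyclic group $Z$. Hence $d\theta=d\beta$ with $\beta$ pulled back from $\Bbb H^3/Z$. After adding a closed form on $\Bbb H^3/Z$ to $\beta$, the period of $\theta-\beta$ on $x$ is zero. Replace $\theta$ by $\theta-\kappa\beta$ and $a$ by $a-\lambda\,d(\kappa\beta)$, where now $\kappa=1$ on the cyclic $V_i^5$ and $\kappa$ is supported in the cyclic $V_i^6$. This gives (2.1.3) on the $V_i^5$.

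If all fields of $\mathfrak v(p)$ vanish at $p$, the active chart is cyclic, by (1.2.1) and (1.2.2). Thus at every point:

(2.2) *either the active chart is cyclic and $a=0$, or some field of $\mathfrak v(p)$ is nonzero at $p$.*

It follows that $a$ restricts to zero on the surface containing $\Sigma$. Pull back $a$ and $\theta$ by a map, close to the identity and commuting with the $\mathfrak n_i$, that collapses a thin normal tube near $\Sigma$ radially onto this surface. This gives (2.1.4) and preserves the other assertions. ∎

Let $M_0$ be the complement of an invariant open neighborhood of $\Sigma$, chosen so that $a$ is supported in the interior of $M_0$.

### e. A residue formula

By (1.1.2), the set $\bigcup(S_i\cap V_i^5)\setminus\Sigma$ is an embedded totally geodesic $4$-manifold. Let $S$ be its double cover on which the normal bundle $L$ is oriented. We use the same notation for subsets of $M$ and their preimages in $S$.

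A bar denotes restriction of fields to $S$. The kernel of $\mathfrak n_i\to\bar{\mathfrak n}_i$ is zero off $S_i$. On $S_i$ it is spanned by a field $R$ that rotates $L$. The algebra $\bar{\mathfrak n}_i$ acts locally freely on $S\cap V_i^6$.

Let $S^+\subset S$ be the set where $\mathfrak n(p)$ has isotropy. Since $\mathfrak n(p')\subset\mathfrak n(p)$ for $p'$ near $p$, the set $S^+\cap M_0$ is compact.

We construct a connection form $\omega$ on the circle bundle of $L$, starting from the normal Levi-Civita connection. Let $\psi_i$ be a fixed cutoff function of $\delta_i$, equal to $1$ on $V_i^3$ and supported in $V_i^4$. For $i=1,2,\dots$ in turn, replace $\omega$ on $S\setminus S_i$ by $\omega-\psi_i\eta_i$. Here $\eta_i(w)=\omega(X)$, where $X\in\mathfrak n_i$ is the field whose value is the orthogonal projection of $w$ to the orbit.

Step $i$ makes $\omega$ vanish on $\mathfrak n_i$ over $V_i^3\setminus S_i$. Later steps preserve this, by (1.1.2). So the final $\omega$ is invariant, and it vanishes on $\mathfrak n(p)$ near every $p\notin S^+$. With $Q$ as in (1.2.3), put $\Omega=Q\,d\omega$.

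**Lemma 2.3.** *The form $\Omega\wedge a$ is supported in $S^+\cap M_0$, and*
$$D:=\int_S\Omega\wedge a=\pm2Q\,\langle p_1(M)\cup f^*\alpha,[M]\rangle .$$
*In particular, $D$ is a nonzero integer.*

*Proof.* Call a metric connection on $TM$ *basic at $p$* if, near $p$, it is $\mathfrak n(p)$-invariant and $\nabla_X=\mathcal L_X$ for $X\in\mathfrak n(p)$. Its curvature is then annihilated by $\mathfrak n(p)$, so $p_1(\nabla)\wedge a=0$ at $p$ by (2.2). For the same reason $\Omega\wedge a$ vanishes off $S^+$.

Being basic is an affine condition on the connection and an open condition on $p$. If $\mathfrak n(p)$ has no isotropy, a basic connection is obtained by subtracting $w\mapsto\nabla X$ from the Levi-Civita connection, with $X$ determined by $w$ as above. An invariant partition of unity gives a connection that is basic on $M_0\setminus S^+$. In the same way $TS$ has a connection that is basic for $\bar{\mathfrak n}(p)$ everywhere.

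Take a thin tube over a compact invariant neighborhood of $S^+\cap M_0$. Radial parallel transport identifies $TM$ there with the pullback of $TS\oplus L$. On $TS$ use the pullback connection. On $L$ interpolate between the pullback of $\omega$ and the flat connection for which the radial unit section is parallel. Give the former the weight $\sigma(r)$, where $\sigma$ decreases from $1$ near $r=0$ to $0$ for $r\ge\delta$. The curvature of this summand is $d(\sigma\omega)$.

This connection is basic where $\sigma=0$. It is also basic near compact subsets of $S\setminus S^+$. Patch it to the previous connection by an invariant cutoff independent of $\delta$. Then $p_1\wedge a$ is supported in the $\delta$-tube, where
$$p_1=p_1(TS)+\sigma^2(d\omega)^2+d(\sigma^2)\wedge\omega\wedge d\omega .$$
As $\delta\to0$, the first two terms contribute nothing. The last contributes $\pm\frac12\int_Sd\omega\wedge a$, the factor $\frac12$ coming from the double cover. ∎

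A component of $S$ that meets some $V_i^7$ with $\dim\bar{\mathfrak n}_i=4$ is a compact orbit. Its fundamental group is virtually nilpotent, so $a$ is exact on it by (1.5.1). We discard these components, which does not change $D$.

### f. The holonomy angle

Call a chart *simple* at a point of $S$ if it is not cyclic and $\dim\bar{\mathfrak v}_i=1$. A simple chart is of one of two kinds:

- vertical, with $\dim\bar{\mathfrak n}_i=1$;
- mixed, with $\bar{\mathfrak k}_i=0$ and $\dim\bar{\mathfrak n}_i\in\{2,3\}$.

Let $G$ be the set of points of $S$ that lie in $V_i^5$ for a simple chart. The lines $\bar{\mathfrak v}_i$ agree on overlaps and define a Seifert fibration of $G$. Let $v$ be its generator, defined up to sign, whose generic orbits have least period $1$. Put $\theta_v=v^\flat/|v|^2$.

Write $G=\bigsqcup_{m\ge0}G_m$, where the time-one orbits in $G_m$ represent $\gamma^{\pm m}$. For $m>0$, fix the sign of $v$ so that they represent $\gamma^m$.

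The *angle* of a loop in $S$ is $Q\int\omega\in\Bbb R/\Bbb Z$, the integral being taken over any closed lift to the circle bundle. Let $t:G\to\Bbb R/\Bbb Z$ be the angle of the time-one orbit of $v$. Then $dt=-\iota_v\Omega$.

**Lemma 2.4.**

(2.4.1) *On $V_i^7$, the form $\Omega$ vanishes on commuting pairs in $\bar{\mathfrak n}_i$. Hence $t$ is invariant, and $\Omega\wedge a=0$ wherever $\dim\bar{\mathfrak v}(p)\ge2$.*

(2.4.2) *Let $p\notin S^+$ have a simple active chart. If the time-one map of a field in $\bar{\mathfrak n}(p)$ is the identity near $p$, its orbit through $p$ has angle zero. In particular $t(p)=0$.*

(2.4.3) *If chart $i$ is simple on a component of $S_i\cap V_i^5$, then $|\Omega|\le C$ there.*

(2.4.4) *The set of points of $S^+$ at which chart $i$ is active and simple is covered by at most $C$ balls of $S_i\cap V_i^4$, of a fixed small radius. The orbits meeting one such ball all meet a normal disk of dimension $4-\dim\bar{\mathfrak n}_i$ and volume at most $C$.*

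(2.4.5) *For every chart, an orbit in $S\cap V_i^6$ has volume at most $C\upsilon_i$.*

*Proof.* If two fields commute on $S$, their bracket is a multiple of $R$, so it vanishes by (1.2.4). Invariance of $\omega$ gives $d\omega(X,X')=\omega([X,X'])=0$. The line $\Bbb Rv$ is an ideal in every $\bar{\mathfrak n}_j$ containing it, hence central, so $t$ is invariant. If $\dim\bar{\mathfrak v}(p)=2$, this algebra is abelian and annihilates $a$, so $\Omega\wedge a=0$. If the dimension is larger, $a$ vanishes on $S$. This proves (2.4.1).

In (2.4.2), the active chart has $\dim\mathfrak n_i=1$ or $\mathfrak k_i=0$. So it has no isotropy. The lifted orbit is horizontal, and it closes up after a rotation of $L$ whose order divides $Q$, by (1.2.3).

In (2.4.3), a chart $j$ that modifies $\omega$ does not contain $R$, so $\mathfrak n_j\subset\mathfrak n_i$. Again $\dim\mathfrak n_j=1$ or $\mathfrak k_j=0$. By (1.2.3) and the Killing equation, $|\nabla X|+|\nabla^2X|\le C|X|$ on $\mathfrak n_j$. Hence $\eta_j$ has bounded $C^1$-norm. At most $C$ modifications occur at any point.

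For (2.4.4), cover $V_i^3$ by $C$ balls of a fixed small radius $r$. Lift $\mathfrak n_i$ to the ball of radius $100r$ in the tangent space at a center, with the pullback metric. Zero sets of Killing fields are convex there. We claim that at most three zero sets of codimension two meet the $r$-ball. Given four, the corresponding fields commute by (1.2.2). Successive nearest point projections then produce a common zero. There the four fields rotate four mutually orthogonal planes in $\Bbb R^6$, which is absurd. This gives the covering. The normal disk is that of the orbit through the center of a ball, since a shortest segment between two orbits is normal to them.

Finally, a fiber in $F(V_i)$ maps onto the orbit by a $1$-Lipschitz submersion whose fibers have volume at least $1/C$. This gives (2.4.5). ∎

We draw three consequences, using (1.2.1). The set $\Sigma$ has codimension two in $S_i$ and does not affect them.

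(2.5.1) The points of $S^+$ with simple active chart form a set of volume at most $C\mathcal V$.

(2.5.2) Consider the points of $S^+\cap G_m$ whose active chart is simple and vertical. The values of $\pm t$ at these points lie in a finite union $I_m$ of closed intervals, and $\sum_m|I_m|\le C\mathcal V$. Indeed, $|dt|\le C|v|\le C\upsilon_i$ on each ball of (2.4.4).

For the third, put $\zeta=\prod(1-\psi_i)$, the product being over the cyclic charts. Then $|d\zeta|\le C$, and $\zeta=0$ wherever the active chart is cyclic. Where $\zeta<1$, (2.1.3) applies and $a=0$.

Let $B\subset S$ be the set where the active chart is simple and $\dim\bar{\mathfrak n}(p)=2$. At a point of $B$ with $\zeta<1$, a cyclic chart $i$ gives a line $\bar{\mathfrak n}_i\subset\bar{\mathfrak n}(p)$. Let $X$ be its generator of generic period $1$, and let $t_X$ be the angle of its time-one orbits. Then $t_X$ is constant on $\bar{\mathfrak n}(p)$-orbits. Moreover $dt_X=0$ off $S^+$, and $|dt_X|\le C|X|\le C\upsilon_i$ on $S^+$.

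By (2.4.4), the integral of $|d\zeta\wedge dt_X|$ over the two-dimensional orbit space of $B\cap\{\zeta<1\}$ is at most $C\mathcal V$. The coarea formula gives the following.

(2.5.3) There is a regular value $u\in(0,1)$ of $\zeta|_S$ such that the total variation of $t_X$ along the orbit space of $B\cap\{\zeta=u\}$ is at most $C\mathcal V$.

Choose an invariant cutoff $\chi$ with compact support in $G$. We require $\chi=1$ near the closure of the set of points of $S^+\cap M_0$ with simple active chart.

**Lemma 2.6** (Uniform distribution). *There are numbers $D_m$, $m\ge1$, almost all zero, such that $D=\sum D_m$ and, for almost every $\tau$,*
$$D_m=\int_{G_m\cap\{t=\tau\}}\chi\,\theta_v\wedge a .$$

*Proof.* At a point of $S$ in the support of $a$, (2.2) leaves two cases. In the first, $\dim\bar{\mathfrak v}(p)\ge2$, and then $\Omega\wedge a=d\chi\wedge a=0$. In the second, the active chart is simple. Then either $\chi=1$ nearby, or $p\notin S^+$ and $t=0$ by (2.4.2).

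On $G$ the field $v$ annihilates $a$ and $d\theta_v$, so $d\theta_v\wedge a=0$. It follows that $\Omega\wedge a=\chi\,dt\wedge\theta_v\wedge a$. It also follows that, for every smooth $\Phi$ on $\Bbb R/\Bbb Z$ with $\Phi(0)=0$,
$$d\big(\chi\,\Phi(t)\,\theta_v\wedge a\big)=\Phi'(t)\,\Omega\wedge a .$$
For $m>0$, Stokes' theorem shows that $t$ pushes $\Omega\wedge a|_{G_m}$ forward to a constant multiple $D_m$ of Lebesgue measure. The coarea formula gives the stated expression.

On $G_0$ the sign of $v$ is ambiguous, so we use odd $\Phi$. This gives $\int_{G_0}\Omega\wedge a=\int_{G_0}\varphi(t)\,\Omega\wedge a$ for every even $\varphi$ of mean one. A simple chart on $G_0$ is vertical. So the right side is zero if $\varphi$ vanishes on $I_0$, and such a $\varphi$ exists by (2.5.2). ∎

### g. Integrality

Let $U\subset S$ be the union of the sets $S\cap V_j^7$ on which $\dim\bar{\mathfrak n}_j=3$. A connected invariant hypersurface of $S$ that meets $U$ is a single compact orbit. Put
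$$K=\big(B\cap S^+\cap\{\zeta\ge u\}\big)\setminus U .$$

The set $K$ is compact. Indeed, a limit point in $\Sigma$ would lie in some $\overline{V_j^6}$ for a strictly larger chart, and the nearby points would lie in $U$. At any other limit point, the active chart cannot be larger, for the same reason.

Call a component of $\{\zeta=u\}$ a *wall* if it meets $K$. There are finitely many walls, and they miss $U$.

Each wall $W$ lies in $B$. The set $W\cap B$ is closed in $W$ because $W$ misses $U$. It is also open. A nearby active chart with $\dim\bar{\mathfrak n}=1$ would have $\bar{\mathfrak n}=\Bbb RX$ by (1.1.2). It would then be cyclic, whereas $\zeta>0$ on $W$.

By (1.5.2), $\pi_1(W)$ has abelian image in $\pi$. Since $\bar{\mathfrak k}=0$, the sheaf $\bar{\mathfrak n}$ has no monodromy near $W$, and it integrates to an effective $T^2$-action. This action is free, because $W$ and $S$ are oriented. Thus $W=T^2\times J$ for a connected $1$-manifold $J$.

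Complete $v$ to a basis $v,x$ of the period lattice, and write $X=n_1x+n_2v$ with $n_1\neq0$. Let $t_x$ be the angle of the $x$-orbits. If $J$ is an interval, then $t=t_x=0$ near both its ends by (2.4.2), and we close it up to a circle. If $W\subset G_m$, then (2.1.1) and (2.1.3) give $\int_x\theta=-mn_2/n_1$.

For a real number $\tau\notin\Bbb Z$ that is a regular value of $t|_J$, put
$$b_W(\tau)=\sum_{w\in J,\ t(w)=\tau}\operatorname{sign}t'(w)\Big(t_x(w)+\frac{n_2}{n_1}\tau\Big)\in\Bbb R/\Bbb Z .$$
We write $\|\cdot\|$ for the distance to the nearest integer.

**Lemma 2.7.** *$\|b_W(\tau_2)-b_W(\tau_1)\|\le\int_J|dt_X|$ for all such $\tau_1<\tau_2$.*

*Proof.* Consider the $1$-manifold $\{(w,\tau)\in J\times[\tau_1,\tau_2]:t(w)\equiv\tau\}$. On it, the function $t_x+n_2\tau/n_1$ has differential $dt_X/n_1$. Hence
$$b_W(\tau_2)-b_W(\tau_1)\equiv\frac1{n_1}\int_JN\,dt_X ,$$
where $N(w)$ is the number of points over $w$. The function $N$ takes at most two values, and they are consecutive. Also $\int_Jdt_X$ is an integer of absolute value less than one, by (2.5.3), so it is zero. The estimate follows. ∎

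Only finitely many $G_m$ meet $K$ or the support of $\chi$. Call $s\in[0,1]$ *good* if, for each of these with $m\ge1$, the value $\tau=ms$ has the following properties:

- it is not in $I_m\cup\{0\}$ modulo $1$;
- it is a regular value of $t$ on $G_m$ and on $G_m\cap\{\zeta=u\}$;
- Lemma 2.6 holds for it.

By (2.5.2), the remaining $s$ form a set of measure at most $C\mathcal V$.

For good $s$, consider the level set $\bigcup_m(G_m\cap\{t=ms\})$. The form $\theta_v\wedge a$ vanishes on it where $\zeta<1$, and also where $\dim\bar{\mathfrak v}(p)\ge2$. Any point of it with simple active chart lies in $S^+$, by (2.4.2). That chart is mixed, since $ms\notin I_m$. So if $\zeta\ge u$, the point lies in $K$ or in $U$.

Let $Z_s$ consist of two parts of the level set. The first is its intersection with $K$. The second is the union of the finitely many components in $U$ that have a simple active chart and meet the support of $a$. By the preceding paragraph, the first part is open and closed in the portion of the level set where $\zeta\ge u$. So $Z_s$ is a compact $3$-manifold with boundary on the walls. We have $a=\lambda\,d\theta$ on $Z_s$, and Lemma 2.6 gives
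$$\int_{Z_s}\theta_v\wedge a=D .\tag{2.8}$$

**Lemma 2.9.** *The circle action generated by $v$ is free on $Z_s$. The quotient surface $F_s$ satisfies*
$$\int_{F_s}\lambda\,\Omega-sD\equiv\sum_W\pm\lambda\, b_W(ms)\pmod 1 ,$$
*with signs independent of $s$.*

*Proof.* An element of the circle that fixes $p\in Z_s$ determines a loop, a power of which represents a power of $\gamma$. Since $\Gamma$ is torsion free, this loop is central in $\pi$. Since $\bar{\mathfrak k}=0$, its monodromy on $\bar{\mathfrak n}(p)$ is trivial. So the differential of the element fixes the tangent space of the orbit, which has dimension at least two. It also fixes the nonzero normal vector $\nabla t$, and it preserves orientation. Hence it is the identity.

Consider the connection $Q\omega-s\theta$ on $L^Q|_{Z_s}$. Its curvature $\Omega-s\,d\theta$ is annihilated by $v$. Its holonomy angle along the $v$-orbits is $t-ms=0$. So it descends to $F_s$.

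The boundary circles of $F_s$ on a wall correspond to the points $w\in J$ with $t(w)=ms$. They are oriented by $\operatorname{sign}t'(w)$, up to a sign that depends only on the wall. Their holonomy angles are $t_x(w)+msn_2/n_1$. Apply Stokes' theorem modulo $1$ to each component of $F_s$, multiply by the integer $\lambda$, and use (2.8). ∎

*Proof of Theorem B.* By Lemmas 2.7 and 2.9 and (2.5.3), there is a constant $\beta_0$ such that, for every good $s$,
$$\|sD+\beta_0\|\le\lambda_*\int_{F_s}|\Omega|+C\lambda_*\mathcal V .$$
On $G$ we have $\Omega\wedge\Omega=2\,dt\wedge\theta_v\wedge\Omega$. As $s$ runs over $[0,1]$, each $ms$ covers the circle uniformly. So the coarea formula, (2.4.3) and (2.5.1) give
$$\int_{\text{good }s}\int_{F_s}|\Omega|\,ds\le C\mathcal V .$$
The values of $s$ that are not good have measure at most $C\mathcal V$. Since $D$ is a nonzero integer,
$$\frac14=\int_0^1\|sD+\beta_0\|\,ds\le C\lambda_*\mathcal V .\qquad∎$$

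## 3. Proof of Theorem A

Let $H$ be the complement of a hyperbolic link in $S^3$ with four components, such as the alternating chain of four rings [Me]. The cusp tori $T_1,\dots,T_4$ generate $H_2(H;\Bbb Z)$, with the single relation $\sum[T_j]=0$. Define $c$ and $\alpha$ by their values on these tori:
$$c=(k,\,-k,\,k+1,\,-k-1),\qquad \alpha=(k(k+1),\,0,\,-k(k+1),\,0).$$
Then $(\lambda_j)=(k+1,0,-k,0)$ and $\lambda_*=k+2$. The class $\bar z=[T_1]+[T_2]=-[T_3]-[T_4]$ has $c(\bar z)=0$ and $\alpha(\bar z)=k(k+1)$.

For connected $X$, we use the isomorphisms $\Omega_2^{SO}(X)\cong H_2(X)$ and $\Omega_4^{SO}(X)\cong\Bbb Z\oplus H_4(X)$. They are given by the fundamental class and the signature [CF].

### h. A small four-manifold with a line bundle

**Lemma 3.1.** *There are a closed oriented Riemannian $4$-manifold $S$, a map $f:S\to E$, and a Hermitian line bundle $L\to S$ with a connection $\omega$, such that*
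$$|\operatorname{Rm}|+|d\omega|+|\nabla d\omega|\le C,\qquad \operatorname{vol}(S)\le C/k .$$
*Moreover $S$ has signature zero, and $e=[d\omega]$ satisfies $e^2[S]=0$ and $\langle e\cup f^*\alpha,[S]\rangle=\pm k(k+1)$.*

*Proof.* For integers $\mu,j,j'$, let $F(\mu,j,j')$ be a union of four tori, mapped to $T_1,\dots,T_4$ with degrees $\mu,\mu,\mu-1,\mu-1$. Give it a line bundle $\eta$ of degrees $j,-j,j',-j'$. Its class in $\Omega_2^{SO}(H\times\Bbb CP^\infty)$ is $(\bar z,0)$, whatever the three integers are.

Let $\xi$ be the pullback of the line bundle associated with $E$. For real $t$, the class $c_1(\eta)-t\,c_1(\xi)$ has absolute value at most
$$A(t)=|j-\mu kt|+|j'-(\mu-1)(k+1)t|$$
on each of the four tori.

For irrational $t$, the integers can be chosen so that $A(t)<1/k$. Indeed, choose integers $l,l'$ with
$$\Big|t-\frac lk+\frac{l'}{k+1}\Big|\le\frac1{2k(k+1)},$$
and choose $\mu$ so that $\mu t$ is very close to $l/k$ modulo $1$.

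Hence finitely many intervals on which some $A$ is less than $1/k$ cover all of $[0,1]$ except for a set of measure $1/k$. On short intervals covering the rest, take $\mu=1$ and arrange $A\le1$. We obtain a partition $0=t_0<\dots<t_N=1$, surfaces $F_i$, and numbers $A_i>0$ such that
$$A\le A_i\ \text{ on }[t_{i-1},t_i],\qquad \sum A_i(t_i-t_{i-1})\le 2/k .$$

Give the tori of $F_i$ flat metrics of area $A_i$. Give $\xi$ and $\eta$ connections with parallel curvatures $b_\xi$ and $b_\eta$. Then $|b_\eta-tb_\xi|\le1$ for $t\in[t_{i-1},t_i]$.

For $i<N$, choose a bordism $W_i$ over $H\times\Bbb CP^\infty$ from $F_i$ to $F_{i+1}$. Choose a bordism $W_N$ from $F_N$ to $F_1$ with $\eta$ replaced by $\eta\otimes\xi$; it exists because $c(\bar z)=0$. Extend the connections over the $W_i$ as products on collars. Apply Lemma 1.4 to $W_i$ and the form $b_\eta-t_ib_\xi$.

For small $\ell>0$, take product cylinders over the $F_i$ of lengths $(t_i-t_{i-1})/\ell$. Join them cyclically by the $W_i$. This gives a closed $3$-manifold $B$ with a map to $H$. Let $S\to B$ be the pullback of $E$, with connection form $\theta$ and metric $g_B+\ell^2\theta^2$.

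Cut $B$ open at the start of the first cylinder, and define a function $t$ there. On $W_i$ put $t=t_i$. Along the $i$-th cylinder let $t$ increase from $t_{i-1}$ to $t_i$, constant near the ends, with $|t'|\le2\ell$ and $|t''|=O(\ell^2)$. Here and below, $O$ refers to $\ell\to0$ with all other choices fixed.

On the pullback of $\eta$ use the connection $\omega=\omega_\eta-t\theta$. The pullback of $\xi$ to $S$ has a tautological section, in which its connection form is $\theta$. This section identifies $\omega_{\eta\otimes\xi}-\theta$ at $t=1$ with $\omega_\eta$ at $t=0$. So we obtain a line bundle $L$ on $S$ with
$$d\omega=b_\eta-tb_\xi-dt\wedge\theta .$$

The quantities $\ell|b_\xi|$, $\ell|\nabla b_\xi|$ and $|t''|/\ell$ are $O(\ell)$. Also $|dt\wedge\theta|\le2$. Hence (1.3) and the remark after it give the asserted bounds for small $\ell$. The volume is
$$\operatorname{vol}(S)=4\sum A_i(t_i-t_{i-1})+O(\ell)\le 8/k+O(\ell).$$

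The manifold $S$ bounds a disk bundle, so its signature is zero. Integration over the circle fibers gives
$$e^2[S]=\pm2\sum_i\int_{t_{i-1}}^{t_i}\!\int_{F_i}(b_\eta-tb_\xi)\,dt=0,\qquad \langle e\cup f^*\alpha,[S]\rangle=\pm\alpha(\bar z).\qquad∎$$

### i. Closing up the disk bundle

Put $z=f_*(e\cap[S])\in H_2(E;\Bbb Z)$, and represent it by a closed connected oriented surface $\Sigma_0\to E$. Let $L_1\to T^2$ have degree one.

Since $H_4(E)=0$, a class in $\Omega_4^{SO}(E\times\Bbb CP^\infty)$ is determined by the signature, the number $e^2$, and the class $z$. So there is a connected bordism $(W,L_W)$ over $E$ from $(S,L)$ to $(\Sigma_0\times T^2,L_1)$.

The remaining piece is in the spirit of Januszkiewicz's example. Take a rational elliptic surface with a section and twelve nodal fibers [GS], and remove neighborhoods of these fibers. The result $P$ is a $T^2$-bundle with structure group $SL_2(\Bbb Z)$ over a sphere with twelve holes. Each boundary monodromy is a right-handed Dehn twist. So, for a suitable orientation of $P$, each boundary component matches the circle bundle of $L_1$.

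The neighborhoods removed have signature zero, so $P$ has signature $\pm8$. Gluing twelve copies of the disk bundle $D(L_1)$ to $P$ gives a closed manifold $V$ with signature $\pm8\pm12\ne0$.

Let $\mathbb S(L_W)$ be the circle bundle of $L_W$. Define $M_k$ by gluing twelve copies of $D(L)\cup\mathbb S(L_W)$ to $\Sigma_0\times P$. It is closed, connected and oriented, and it has a natural map $f$ to $E$.

**Lemma 3.2.** *$\langle p_1(M_k)\cup f^*\alpha,[M_k]\rangle\ne0$, and $\operatorname{MinVol}(M_k)\le C/k$.*

*Proof.* The disk bundle of $L_W$ gives a bordism over $E$ from $M_k$ to $\Sigma_0\times V$. So the number equals $\pm3\operatorname{sign}(V)\,k(k+1)$, which is nonzero.

We construct the metric piece by piece, with a small parameter $\delta>0$.

On $D(L)$ use $g_S+dr^2+\phi(r)^2\omega^2$. Here $\phi=2\pi r$ near $r=0$; afterwards $\phi$ decays exponentially and levels off at the constant $\delta$. We can arrange that $\phi$, $|\phi'|$, $|\phi''|/\phi$ and $\int\phi\,dr$ are at most $C$. By (1.3), the curvature is at most $C$. The volume is at most $C\operatorname{vol}(S)$.

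Give $\Sigma_0$ a metric with $|\sec|\le1$. Give $T^2$ the metric $dx^2+dy^2$ of area one, and $L_1$ the connection $dw+y\,dx$, where $w$ is the fiber coordinate. Extend the connections over $W$, and extend the metrics by Lemma 1.4. On $\mathbb S(L_W)$ use the connection metric with fibers of length $\delta$. Its curvature is at most $C$, and its volume tends to zero with $\delta$.

Next attach the product of $\Sigma_0$ with a collar carrying the metric
$$dr^2+dy^2+\phi(r)^2dx^2+\delta^2(dw+y\,dx)^2 .$$
Now $\phi$ decreases exponentially from $1$ to $\delta$, is constant near the ends, and satisfies $|\phi'|,|\phi''|\le C\phi$. The form $dy\wedge dx$ and its covariant derivative have norm at most $C/\delta$. So (1.3) again bounds the curvature by $C$, and the volume tends to zero with $\delta$.

At the far end, the collar metric has the form $g'+\delta^2h$. Here $g'$ is a metric on the base of $P$, and $h$ is a family of flat metrics on the fibers, transverse to the flat connection. Extend $g'$ and $h$ over $P$ once and for all. The metrics $g'+\delta^2h$ are locally isometric for all $\delta$, and their volumes tend to zero with $\delta$. Take the product with $\Sigma_0$.

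For small $\delta$, these pieces form a smooth metric on $M_k$ with $|\sec|\le C$ and volume at most $C/k$. A universal rescaling finishes the proof. ∎

*Proof of Theorem A.* Lemma 3.2 gives the upper bound. It also shows that Theorem B applies to $M_k$ with $\lambda_*=k+2$. Therefore
$$\frac1{C(k+2)}\le\operatorname{MinVol}(M_k)\le\frac Ck .\qquad∎$$
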